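\documentclass[12pt,a4paper]{article}

\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dimo}{\noindent \emph{Proof. }}
\newcommand{\qed}{\hfill $\Box$\par\medskip}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{\bf Detecting non-partitionable spheres \\ by counting residues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact PL manifold of dimension at least three has a regular cell decomposition whose barycentric subdivision is not partitionable. The obstruction is an Euler characteristic, computed from the residues of the dual edge-coloured graph inside an explicit 3-ball with 25 tetrahedra.
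\par
As a consequence, Garsia's conjecture that order complexes of Cohen--Macaulay posets are partitionable is false, even for Gorenstein* posets. We also obtain non-partitionable simplicial spheres and balls in every dimension $d\ge 3$, and Gorenstein edge ideals for which Stanley's depth inequality fails.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

A recurring theme in combinatorial topology is the comparison between the topological properties of a complex and the ways in which it can be taken apart. One of the weakest useful decompositions is a {\it partition}: a splitting of the set of faces into Boolean intervals, each having a facet as its top element. Every shellable complex has a partition. When a partition exists, the entries of the $h$-vector count the intervals by the size of their bottom elements.

Stanley \cite{Sta} conjectured that all Cohen--Macaulay complexes are partitionable, and Garsia \cite{Gar} made the same conjecture for order complexes of Cohen--Macaulay posets. Stanley's conjecture was disproved by Duval, Goeckner, Klivans and Martin \cite{DGKM}. Juhnke-Kubitzke and Venturello \cite{JV} then turned that example into a balanced one. Both complexes consist of many copies of one piece glued along a common subcomplex. They are not manifolds, and they are not order complexes. As far as we know, two problems have therefore remained open:
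\begin{itemize}
\item Garsia's conjecture itself;
\item whether every simplicial sphere, or every simplicial ball, is partitionable (see \cite{KO} and \cite{DGKM} for background).
\end{itemize}

In the present paper both are settled in the negative, by a single construction.

\begin{theorem}\label{Thm:1}
Let $M$ be a compact connected PL manifold of dimension $d\ge 3$, with or without boundary. Then $M$ has a regular cell decomposition whose barycentric subdivision is a non-partitionable PL triangulation of $M$.
\end{theorem}

Recall that a poset is {\it Gorenstein*} if its order complex is a homology sphere, and that such posets are Cohen--Macaulay. The main consequences of Theorem~\ref{Thm:1} are the following.

\begin{theorem}\label{Thm:2}
For every $d\ge 3$:
\begin{itemize}
\item[(a)] there are a simplicial PL $d$-sphere and a simplicial PL $d$-ball which are flag, balanced and not partitionable;
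\item[(b)] there is a poset, Gorenstein* over every field, whose order complex has dimension $d$ and is not partitionable; hence Garsia's conjecture is false;
\item[(c)] over every field there is an ideal $\mathfrak a$ in a polynomial ring $S$, generated by squarefree quadratic monomials, such that $S/\mathfrak a$ is Gorenstein of dimension $d+1$ and its Stanley depth is smaller than its depth.
\end{itemize}
\end{theorem}

The bound $d\ge 3$ in statement (a) is sharp, since spheres and balls of lower dimension are shellable.

\medskip

The language of residues comes from crystallization theory, as used by Casali and Cristofori \cite{CC}. There, the faces of a coloured triangulation are read as {\it residues} of its dual edge-coloured graph. An Euler characteristic count of the residues then shows that the topology forces many facets, when the number of vertices is fixed. We make a similar count on a portion of the dual graph, and compare it with a partition. The count forces this portion to contain a sink or a source of the residue of one of four given vertices. But the residue of a vertex has only one sink and one source. It is then enough to place many such portions on few vertices.

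Two other ideas should be credited. The final pigeonhole argument is in the spirit of \cite{DGKM}; here the copies only have to share isolated vertices, and this is why they fit inside a manifold. The local part of the count is a discrete Poincar\'e--Hopf argument, akin to the combinatorial area argument for taut ideal triangulations \cite{La}.

\section{Basic notions on coloured triangulations and partitions}\label{sec:basic}

All complexes are finite simplicial complexes. Faces are regarded as sets of vertices, the empty set included, and $|\sigma|$ is the cardinality of $\sigma$. Triangulations of manifolds are always PL.

A pure $d$-complex is {\it coloured}, or {\it balanced}, if its vertices are labelled by $\{0,\dots,d\}$ so that each facet receives all labels. The {\it dual graph} of a coloured triangulation has one node for each facet. Two nodes are joined by an $i$-coloured edge if the facets share the face opposite to their $i$-labelled vertices. For a set $D$ of colours, a {\it $D$-residue} is a component of the spanning subgraph formed by the edges with colours in $D$. The $D$-residues correspond bijectively to the faces whose labels are the colours not in $D$: see \cite[Section~2]{CC}.

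The {\it order complex} $\Delta(P)$ of a poset $P$ has the chains of $P$ as faces. It is {\it flag}, i.e.\ pairwise adjacent vertices always span a face. If $P$ is graded, $\Delta(P)$ is coloured by rank.

\begin{definition}
A {\rm partition} of a pure complex $K$ assigns to each facet $F$ a subset $R(F)\subseteq F$, so that each face of $K$ lies in exactly one of the intervals
$$[R(F),F]=\{\sigma \mid R(F)\subseteq\sigma\subseteq F\}.$$
The complex is {\rm partitionable} if it has a partition.
\end{definition}

\begin{definition}
Given a partition, a facet $F$ is {\rm extremal at} a vertex $v\in F$ if $R(F)\setminus\{v\}$ is either empty or equal to $F\setminus\{v\}$.
\end{definition}

If each edge of the dual graph is directed towards the facet whose interval contains the common face, the facets extremal at $v$ are the sinks and the sources of the residue of $v$. The following facts are standard.

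\begin{proposition}\label{Prop:links}
Let $R$ be a partition of $K$.
\begin{itemize}
\item[(a)] For each face $\sigma$, the intervals $[R(F)\setminus\sigma,\,F\setminus\sigma]$, with $F\supseteq\sigma$, form a partition of $\lk\sigma$.
\item[(b)] If the link of a vertex $v$ is a $2$-sphere, exactly two facets are extremal at $v$.
\end{itemize}
\end{proposition}

\dimo
For $\rho\in\lk\sigma$, we have $\rho\cup\sigma\in[R(F),F]$ if and only if $F\supseteq\sigma$ and $\rho\in[R(F)\setminus\sigma,F\setminus\sigma]$. This proves (a).

Now consider the partition of $\lk v$. Exactly one interval contains the empty face. Moreover, $\sum_{\rho\in\lk v}(-1)^{|\rho|}=1-\chi(\mathbb S^2)=-1$. An interval consisting of a single triangle contributes $-1$ to this sum, and every other interval contributes $0$. So exactly one interval consists of a single triangle, and (b) follows.
\qed

Our cell decompositions arise from an elementary construction. A {\it shading} of a complex $X$ declares each vertex to be black or white, with no restriction. A non-empty face is {\it black} or {\it white} if all its vertices are so, and {\it mixed} otherwise.

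\begin{definition}
For a shaded complex $X$, let $P(X)$ be the set of all black faces and all white faces of $X$, ordered as follows:
\begin{itemize}
\item black faces are ordered by inclusion;
\item white faces are ordered by reverse inclusion;
\item a black face $\sigma$ is below a white face $\tau$ if and only if $\sigma\cup\tau\in X$, and no white face is below a black one.
\end{itemize}
We write $X^\sharp=\Delta(P(X))$. The {\rm carrier} of a chain is the union of its members, which is a face of $X$. The facets of $X^\sharp$ are called {\rm flags}.
\end{definition}

The relation is transitive because subsets of faces are faces. If $X$ is pure of dimension $d$, then $P(X)$ is graded: a black face $\sigma$ has rank $\dim\sigma$, and a white face $\tau$ has rank $d-\dim\tau$.

\begin{proposition}\label{Prop:shading}
Let $X$ be a shaded complex.
\begin{itemize}
\item[(a)] $X^\sharp$ is a subdivision of $X$.
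\item[(b)] For each white face $\tau$, the elements strictly below $\tau$ form a poset isomorphic to $P(\lk\tau)$.
\item[(c)] If $X$ triangulates a compact manifold $M$ and all boundary vertices are black, then $P(X)$ is the face poset of a regular cell decomposition of $M$, with barycentric subdivision $X^\sharp$.
\end{itemize}
\end{proposition}

\dimo
Write a face of $X$ as $\sigma\cup\tau$, where $\sigma$ and $\tau$ are its black and white parts. The chains with carrier contained in it form the join of the barycentric subdivisions of $\sigma$ and of $\tau$. These joins fit together, which proves (a).

The isomorphism in (b) fixes each black face and sends a white face $\tau'\supsetneq\tau$ to $\tau'\setminus\tau$.

In case (c), each white face is interior, so its link is a sphere. By (a) and (b), the elements strictly below a white element of rank $r$ have an $(r-1)$-sphere as order complex. The same is clear for black elements. This property characterizes the face posets of regular cell complexes \cite{Bj}.
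\qed

\section{A 3-ball with four special vertices}\label{sec:ball}

Take six black vertices $u_0,u_1,u_2,u_3,s_1,s_2$ and six white vertices $w_0,w_1,w_2,w_3,t_1,t_2$. The four vertices $u_1,u_2,w_1,w_2$ are called {\it special}. Put
$$\bar u_1=u_0,\qquad \bar u_2=u_3,\qquad \bar w_1=w_0,\qquad \bar w_2=w_3.$$
Let $B$ be the shaded complex generated by the $25$ tetrahedra of Table~1, where $i,j\in\{1,2\}$ and $k\in\{0,1,2\}$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
type & tetrahedra & number\\ \hline\hline
I & $u_1u_2w_1w_2$ & 1\\ \hline
II & $w_js_ju_ku_{k+1}$ \ and \ $u_it_iw_kw_{k+1}$ & 12\\ \hline
III & $w_j\bar w_js_j\bar u_i$ \ and \ $u_i\bar u_it_i\bar w_j$ & 8\\ \hline
IV & $u_i\bar u_iw_j\bar w_j$ & 4\\ \hline
\end{tabular}

\medskip
Table~1
\end{center}

The list is invariant under each of the following operations:
\begin{itemize}
\item reversing the order of the $u_k$ and exchanging $t_1$ with $t_2$;
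\item reversing the order of the $w_k$ and exchanging $s_1$ with $s_2$;
\item exchanging the letters $u$ and $w$, and the letters $s$ and $t$.
\end{itemize}
These symmetries permute the special vertices transitively.

\begin{proposition}\label{Prop:ball}
$B$ is a PL $3$-ball, and the special vertices lie on its boundary.
\end{proposition}

\dimo
We repeatedly use the fact that two PL $3$-balls which intersect in a common boundary disc form a PL $3$-ball.

Fix $i\in\{1,2\}$. The join of the edge $u_i\bar u_i$ with the path
$$s_1,\ w_1,\ w_0,\ t_i,\ w_3,\ w_2,\ s_2$$
is a ball with six tetrahedra. Add to it, in this order,
$$u_it_iw_0w_1,\quad u_it_iw_2w_3,\quad u_it_iw_1w_2,\quad \bar u_is_1w_0w_1,\quad \bar u_is_2w_2w_3.$$
These tetrahedra introduce the edges $t_iw_1$, $t_iw_2$, $w_1w_2$, $s_1w_0$, $s_2w_3$, respectively. Each of them meets the previous ball in its two triangles not containing the new edge, and both are boundary triangles. So we obtain a ball $B_i$ with eleven tetrahedra.

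Now add $u_1u_2w_1w_2$ to $B_1$, along the triangle $u_1w_1w_2$. Then add $u_1u_2w_js_j$, for $j=1,2$, along the triangles $u_1w_js_j$ and $u_1u_2w_j$. The result is a ball $B_1'$ with fourteen tetrahedra, and $B=B_1'\cup B_2$.

The common vertices of $B_1'$ and $B_2$ are
$$w_0,\ s_1,\ w_1,\ u_2,\ w_2,\ s_2,\ w_3.$$
The subcomplex which they induce in $B_1'$ is the disc formed by the five triples of consecutive terms of this sequence. Each of these triangles lies in exactly one tetrahedron of $B_1'$ and in exactly one of $B_2$. Hence $B$ is a ball.

Finally, each of the triangles $s_1u_1u_2$ and $t_1w_1w_2$ lies in only one tetrahedron of $B$.
\qed

\begin{proposition}\label{Prop:interior}
Each mixed face of $B$ containing a special vertex is interior to $B$. Hence, if $B$ is a subcomplex of a triangulated $3$-manifold $X$, all faces of $X$ containing such a face belong to $B$.
\end{proposition}

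\dimo
Such a face contains a mixed edge with a special endpoint, and by symmetry this edge may be taken to be $u_1w_1$, $u_1w_0$ or $u_1t_1$. By Table~1, the links of these edges in $B$ are the cycles
$$(u_2,w_2,t_1,w_0,u_0,s_1),\qquad (t_1,w_1,u_0),\qquad (w_0,w_1,w_2,w_3,u_0).$$
So the three edges are interior to $B$. The link of an edge of $X$ is a cycle or a path, so these cycles are also the full links in $X$.
\qed

\section{Counting residues}\label{sec:count}

Throughout this section, $X$ is a shaded triangulation of a compact $3$-manifold containing $B$ as a shaded subcomplex.

Call {\it special} the six elements
$$u_1,\quad u_2,\quad u_1u_2,\quad w_1,\quad w_2,\quad w_1w_2$$
of $P(B)$. Let $\mathcal I$ be the set of all chains of $P(B)$ which contain a black element, a white element and a special element. The special element may be one of the first two.

The carrier of a chain of $\mathcal I$ is mixed and contains a special vertex. By Proposition~\ref{Prop:interior}, each chain of $\mathcal I$ is therefore an interior face of $X^\sharp$, and
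\begin{equation}\label{eq:up}
c\in\mathcal I,\quad c\subseteq c'\in X^\sharp\quad\Longrightarrow\quad c'\in\mathcal I.
\end{equation}
Chains of $\mathcal I$ have four, three or two elements. They correspond, respectively, to nodes, edges and bicoloured cycles of the dual graph of $X^\sharp$.

For a flag $F\in\mathcal I$ and a set of colours $D\subseteq\{0,1,2,3\}$, let $F_{\widehat D}$ be obtained from $F$ by deleting the elements with rank in $D$. The residues through $F$ which belong to $\mathcal I$ are recorded by
$$L_F=\{D\mid F_{\widehat D}\in\mathcal I\}.$$
By (\ref{eq:up}), $L_F$ is a simplicial complex. Its faces have at most two elements, so it is a graph whose vertices are colours.

\begin{proposition}\label{Prop:local}
The flags of $\mathcal I$ and their graphs $L_F$ are those of Table~2. In the three middle rows, $F$ has exactly one special vertex $v$ as an element, and the vertices of $L_F$ are the three colours different from the rank of $v$.
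\end{proposition}

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
type of carrier & special vertices in $F$ & number of flags & $L_F$\\ \hline\hline
I & two & 4 & cycle $(0,2,1,3)$\\ \hline
II & one & 72 & cycle on three colours\\ \hline
III & one & 16 & path on three colours\\ \hline
IV & one & 8 & path on three colours\\ \hline
IV & two & 4 & path $0,2,1,3$\\ \hline
\end{tabular}

\medskip
Table~2
\end{center}

\dimo
Every tetrahedron of $B$ is mixed. So each flag of $B^\sharp$ has a black vertex in rank $0$ and a white vertex in rank $3$, and it lies in $\mathcal I$ exactly when one of these two vertices is special.

A tetrahedron of type II is the join of a special vertex $v$ with a triangle of the opposite shade. It carries six flags, all containing $v$. A subchain of such a flag lies in $\mathcal I$ if and only if it contains $v$ and some other element. This gives the second row.

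Each remaining tetrahedron is the join of a black edge with a white edge, and carries four flags. The black elements of such a flag have ranks $0,1$ and the white ones have ranks $2,3$. Thus $F_{\widehat D}$ has both shades if and only if $D$ contains neither $\{0,1\}$ nor $\{2,3\}$, that is, if and only if $D$ is a face of the cycle $C=(0,2,1,3)$.

In type I all elements are special, so $L_F=C$. In types III and IV neither of the two edges is special. If $F$ has exactly one special vertex $v$, then $v$ cannot be deleted, so $L_F$ is $C$ with the rank of $v$ removed. This happens for two flags in each tetrahedron of type III or IV. If $F$ has two special vertices, they cannot both be deleted, so $L_F$ is $C$ without the edge $\{0,3\}$. This happens for one flag in each tetrahedron of type IV, and for none in type III.
\qed

\begin{proposition}\label{Prop:euler}
$\displaystyle\sum_{c\in\mathcal I}(-1)^{|c|}=1.$
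\end{proposition}

\dimo
By Table~2, $\mathcal I$ contains $104$ flags.

Each three-element chain of $\mathcal I$ lies in exactly two flags, both in $\mathcal I$. A flag $F\in\mathcal I$ contains one such chain for each vertex of $L_F$. So their number is $(8\cdot4+96\cdot3)/2=160$.

The two-element chains are the pairs formed by a black face $\sigma$ and a white face $\tau$, at least one of them special, with $\sigma\cup\tau\in B$. The white faces in the link of $u_i$ in $B$ form the cone from $t_i$ over the path $w_0,w_1,w_2,w_3$; there are $5+7+3=15$ of them. The white faces in the link of $u_1u_2$ are $w_1$, $w_2$ and $w_1w_2$. Hence $\sigma$ is special in $33$ pairs. By symmetry $\tau$ is special in $33$ pairs, and both are special in $9$. So there are $57$ two-element chains.

The sum is $104-160+57=1$.
\qed

We can now compare this count with a partition.

\begin{proposition}\label{Prop:key}
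For every partition of $X^\sharp$, some flag of $B^\sharp$ is extremal at one of the four special vertices.
\end{proposition}

\dimo
Let $R$ be the partition. By (\ref{eq:up}), each chain of $\mathcal I$ lies in the interval of a flag of $\mathcal I$. Proposition~\ref{Prop:euler} therefore gives
$$\sum_{F}\iota(F)=1,\qquad\text{where}\quad \iota(F)=\sum_{c\,\in\,\mathcal I\cap[R(F),F]}(-1)^{|c|}$$
and $F$ runs over the flags of $\mathcal I$. Choose $F$ with $\iota(F)>0$.

Let $J$ be the set of ranks of the elements of $F\setminus R(F)$, and let $L_F[J]$ be the subgraph of $L_F$ induced by its vertices lying in $J$. The interval $[R(F),F]$ consists of the chains $F_{\widehat D}$ with $D\subseteq J$. Hence
$$\iota(F)=\sum_{D\in L_F,\ D\subseteq J}(-1)^{|D|}=1-\chi(L_F[J]).$$
A non-empty forest has positive Euler characteristic, and $L_F$ is a path or a cycle. So $L_F[J]$ is either empty or the whole of $L_F$. In other words, $J$ contains either none or all of the vertices of $L_F$.

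By Proposition~\ref{Prop:local}, there is a special vertex $v\in F$ such that the ranks of all three elements of $F\setminus\{v\}$ are vertices of $L_F$. Thus $R(F)$ contains either all or none of these three elements, and $F$ is extremal at $v$.
\qed

\section{Non-partitionable decompositions of PL manifolds}\label{sec:main}

Take $81$ copies $B_{x,y}$ of the shaded ball $B$, indexed by $(x,y)\in\mathbb Z_9\times\mathbb Z_9$. Give the special vertices $u_1,u_2,w_1,w_2$ of $B_{x,y}$ the names
$$(1,x),\qquad (2,y),\qquad (3,x+y),\qquad (4,x-y),$$
respectively. Let $G$ be obtained from the disjoint union of the copies by identifying special vertices with the same name.

Since $2$ is invertible in $\mathbb Z_9$, any two of the four names determine $(x,y)$. So two copies share at most one vertex. Consequently $G$ is a simplicial complex containing each $B_{x,y}$ as a subcomplex. The shadings of the copies agree, and $G$ has $36$ special vertices.

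To complete $G$ to a sphere we use the following result of Adiprasito and Pat\'akov\'a.

\begin{proposition}\label{Prop:AP}{\rm (\cite{AP})}
If a finite simplicial complex admits a PL embedding into a closed PL manifold, then it is isomorphic to a subcomplex of some triangulation of that manifold.
\end{proposition}

\begin{proposition}\label{Prop:embed}
$G$ is a subcomplex of a triangulation $X_0$ of $\mathbb S^3$.
\end{proposition}

\dimo
Consider the bipartite graph which joins each of the $81$ indices $(x,y)$ to its four names. Embed it in $\mathbb R^3$ with straight edges, by placing its vertices in general position. The four edges at $(x,y)$ form a tree $T_{x,y}$, and two of these trees meet at most in a common leaf.

Thicken $T_{x,y}$ by taking a small convex polytope around its centre and attaching four thin pyramids, whose apexes are the four leaves. This gives a PL $3$-ball $N_{x,y}$ with the leaves on its boundary. If the thickenings are thin enough, two of these balls meet only in a common leaf of their trees.

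Any two ordered quadruples of distinct points on the boundary of a PL $3$-ball are related by a PL homeomorphism of the ball. So Proposition~\ref{Prop:ball} gives a PL homeomorphism $B_{x,y}\to N_{x,y}$ sending each special vertex to the leaf with its name. Together, these maps form a PL embedding of $G$ into $\mathbb R^3\subset\mathbb S^3$, and Proposition~\ref{Prop:AP} applies.
\qed

\begin{proposition}\label{Prop:pigeon}
Let $X$ be a shaded triangulation of a compact $3$-manifold containing $G$, as a shaded subcomplex, in its interior. Then $X^\sharp$ is not partitionable.
\end{proposition}

\dimo
Suppose that $X^\sharp$ has a partition. By Proposition~\ref{Prop:key}, each $B_{x,y}^\sharp$ contains a flag extremal at a special vertex of $G$. Distinct copies share no tetrahedron, so these $81$ flags are distinct.

On the other hand, the link in $X^\sharp$ of each of the $36$ special vertices is a $2$-sphere. By Proposition~\ref{Prop:links}(b), at most $72$ flags are extremal at a special vertex. This is a contradiction.
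\qed

\noindent\emph{Proof of Theorem~\ref{Thm:1}.}
Extend the shading of $G$ to $X_0$ by declaring all other vertices black. Fix a triangulation of $M$ having a facet $\Phi$ disjoint from $\partial M$.

Suppose first that $d=3$. Some triangles of $G$ lie in only one tetrahedron of $G$, so $X_0$ has a tetrahedron outside $G$. Form the connected sum of $X_0$ and $M$ along this tetrahedron and $\Phi$, and declare all vertices outside $X_0$ black. We obtain a shaded triangulation $X$ of $M$ which contains $G$ in its interior and has only black vertices on the boundary. The statement follows from Propositions~\ref{Prop:shading} and~\ref{Prop:pigeon}.

Now let $d\ge4$. Let $\Sigma$ be the boundary of a $(d-3)$-simplex, and let $\tau$ be one of its facets. Make the vertices of $\tau$ white and the remaining vertex of $\Sigma$ black. The join $X_0*\Sigma$ is a shaded PL $d$-sphere, in which $\lk\tau=X_0$. Form its connected sum with $M$ along $\Phi$ and a facet not containing $\tau$, and declare all further vertices black. This gives a shaded triangulation $X$ of $M$, with black boundary vertices, in which $\lk\tau$ is still $X_0$.

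By Proposition~\ref{Prop:shading}(c), $X^\sharp$ is the barycentric subdivision of a regular cell decomposition of $M$. Take a saturated chain of $P(X)$ going from $\tau$ up to a maximal element. By Proposition~\ref{Prop:shading}(b), its link in $X^\sharp$ is isomorphic to $X_0^\sharp$. This link is not partitionable, by Proposition~\ref{Prop:pigeon}. Hence $X^\sharp$ is not partitionable, by Proposition~\ref{Prop:links}(a).
\qed

\noindent\emph{Proof of Theorem~\ref{Thm:2}.}
Apply Theorem~\ref{Thm:1} to the $d$-sphere and to the $d$-ball. The resulting complexes are order complexes of graded posets, so they are flag and balanced. This proves (a).

Let $P$ be the poset obtained for the sphere. Since $\Delta(P)$ is a PL sphere, $P$ is Gorenstein*, and in particular Cohen--Macaulay, over every field. This proves (b).

For (c), let $\mathfrak a$ be the Stanley--Reisner ideal of $\Delta(P)$. It is generated by the products of two variables corresponding to incomparable elements of $P$. The face ring of a simplicial $d$-sphere is Gorenstein of dimension $d+1$ \cite[Chapter~II]{StaBook}. Herzog, Soleyman Jahan and Yassemi \cite{HSY} proved that the face ring of a Cohen--Macaulay complex has Stanley depth at least equal to its depth if and only if the complex is partitionable. Statement (c) follows.
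\qed

\begin{remark}
In the cell decomposition with face poset $P(X_0)$, the black special vertices are $0$-cells and the white ones are $3$-cells. Each of these $3$-cells meets nine copies of $B$, so it has a large boundary. The construction therefore does not decide whether the barycentric subdivision of a Cohen--Macaulay {\rm simplicial} complex must be partitionable. Nor does it apply to Cohen--Macaulay complexes of dimension two.
\end{remark}

No attempt has been made to keep the examples small. It would be interesting to know the least number of facets of a non-partitionable coloured $3$-sphere, and whether other residue counts can reach the two cases just mentioned.

\end{document}
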